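\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\GG}{{\mathbb G}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\calb}{\mathcal{B}}
\newcommand{\cale}{\mathcal{E}}
\newcommand{\calg}{\mathcal{G}}
\newcommand{\calh}{\mathcal{H}}
\newcommand{\call}{\mathcal{L}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calp}{\mathcal{P}}
\newcommand{\calz}{\mathcal{Z}}
\newcommand{\grass}{\mathrm{Grass}}
\newcommand{\flag}{\mathrm{Flag}}
\newcommand{\hilb}{\mathrm{Hilb}}
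\newcommand{\chilb}{\mathrm{CHilb}}
\newcommand{\sym}{\mathrm{Sym}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\spec}{Spec}

\title[Hyperbolicity via Frobenius degeneration]{Hyperbolicity of generic hypersurfaces of quadratic degree in any projective variety via Frobenius degeneration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be a complex projective variety of dimension $n+1$, possibly singular, and let $H$ be a very ample divisor on $Y$. Using a degeneration to characteristic $2$ on the curvilinear Hilbert scheme, we prove that a Zariski generic hypersurface $X\in|dH|$ and its complement are Kobayashi hyperbolic when $d\ge 5\cdot10^4(n+1)^2$. In particular $X$ satisfies the Green-Griffiths-Lang conjecture, with empty exceptional set. The earlier bounds for an arbitrary ambient manifold grow faster than $n^{2n}$.
\end{abstract}

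\maketitle

\section{Introduction}\label{sec:intro}

Differential equations for holomorphic curves in a complex manifold $X$ live on the bundle $J_kX$ of $k$-jets of germs $(\CC,0)\to X$, see \cite{gg,dem}. A jet with nonzero first derivative, taken modulo the group $\GG_k$ of reparametrisations, is the same thing as a subscheme of $X$ isomorphic to $\spec\CC[t]/(t^{k+1})$. Such subschemes are called curvilinear. The curvilinear Hilbert scheme $\chilb^k(X)$ is the closure of the set of curvilinear subschemes of length $k$ in the Hilbert scheme of $k$ points on $X$. It compactifies the space of regular $(k-1)$-jets modulo reparametrisation \cite{bsz,btaut}, and it carries the tautological bundle $\calo_X^{[k]}$, whose fibre at $\xi$ is $H^0(\calo_\xi)$.

We study the positivity of this bundle by reduction modulo $2$. If $q\ge k$ is a power of $2$, then in characteristic $2$ every $q$th power of a function is constant on every subscheme of length $k$ supported at one point. For a suitable hypersurface, the condition of containing such a subscheme therefore becomes a system of linear equations with coefficients of low degree. This leads to the following result. Throughout, \emph{generic} means outside a proper Zariski closed subset.

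\begin{theorem}\label{maintechnical}
Let $Y$ be a smooth complex projective variety of dimension $n+1\ge2$ and let $H$ be a very ample divisor on $Y$. Let $k=70(n+1)$ and $d\ge5\cdot10^4(n+1)^2$. Then for generic $X\in|dH|$ the line bundle $\det\calo_X^{[k]}$ is ample on $\chilb^k(X)$.
\end{theorem}

Neither $k$ nor the bound on $d$ involves the degree or the Chern classes of $Y$.

According to the Green-Griffiths-Lang (GGL) conjecture \cite{gg,lang}, the nonconstant entire curves $f:\CC\to X$ in a projective variety of general type all lie in one proper algebraic subset. When there are no such curves, $X$ is Kobayashi hyperbolic by Brody's theorem. Kobayashi conjectured that this happens for generic hypersurfaces of large degree, and that their complements are hyperbolic too; see \cite{kob}.

For generic hypersurfaces of $\PP^{n+1}$, Diverio, Merker and Rousseau \cite{dmr} proved the GGL conjecture in degree $d\ge2^{n^5}$ by the method of Siu \cite{siu}. B\'erczi \cite{berczi} lowered this to $n^{9n}$ by equivariant localisation, and Darondeau \cite{dar} obtained $(5n)^2n^n$. B\'erczi and Kirwan \cite{bk} reached the polynomial bound $16n^3(5n+4)$. Together with work of Riedl and Yang \cite{ry}, this gives hyperbolicity for $d\ge16(2n-1)^3(10n-1)$. Cadorel \cite{cad} found another proof of a polynomial bound, and much smaller bounds are known for surfaces in $\PP^3$, see \cite{xz}. Recently Guo, Hou and Xie \cite{ghx} proved that for large $n$ almost every hypersurface of the optimal degree $d\ge2n$ in $\PP^{n+1}$ is hyperbolic. Their set of good equations has full measure, but their method does not show that it contains a Zariski open set.

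These results concern the ambient space $\PP^{n+1}$, and Siu's method relies on its vector fields. For an arbitrary polarised manifold $(Y,H)$, hyperbolicity of generic $X\in|dH|$ with $d$ large is a theorem of Brotbek \cite{brotbek}, and the case of complements is due to Brotbek and Deng \cite{bdeng}. Deng \cite{deng} and Demailly \cite{dem20} made Brotbek's theorem effective. To our knowledge the best bound in this generality is Demailly's, of order $(en)^{2n+2}$. We replace it by a quadratic one, allow $Y$ to be singular, and bound the codimension of the set of exceptional equations.

\begin{theorem}\label{mainthm}
Let $Y$ be a complex projective variety of dimension $n+1\ge2$, let $H$ be a very ample divisor on $Y$, and let
\[d\ge5\cdot10^4(n+1)^2.\]
There is a Zariski closed subset $B\subset|dH|$ of codimension at least $d/(5\cdot10^4)$ such that every $X\in|dH|\setminus B$ has the following properties.
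\begin{enumerate}
\item $X$ contains no nonconstant entire curve, so it is Kobayashi hyperbolic.
\item $Y\setminus X$ is Kobayashi hyperbolic and hyperbolically embedded in $Y$.
\item Every nonconstant entire curve $f:\CC\to Y$ satisfies
\[\frac d{32}\,T_f(r,H)\le N_f^{(\sqrt d)}(r,X)+O(\log^+T_f(r,H)+\log r)\]
for $r$ outside a set of finite measure.
\end{enumerate}
\end{theorem}

Here $T_f$ is the Nevanlinna characteristic and $N_f^{(j)}$ is the counting function truncated at level $j$. For $Y=\PP^{n+1}$ our bound is smaller than that of \cite{berczi} when $n\ge3$. It is smaller than the hyperbolicity bound of \cite{bk} when $n\ge8$, and than the GGL bound of \cite{bk} when $n\ge26$. The codimension of $B$ has the optimal order in $d$, because the hypersurfaces of $\PP^{n+1}$ containing a line have codimension $d+1-2n$.

We do not reach the degrees suggested by projective space, namely $n+3$ for algebraic degeneracy and about $2n$ for hyperbolicity. The constant $5\cdot10^4$ has not been optimised, but the exponent $2$ is the limit of our method; see Remark \ref{limit}.

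The overall plan is Brotbek's \cite{brotbek}: find a Zariski open positivity property of Wronskians, and verify it on equations of Fermat type with generic polynomial coefficients by mapping to a Grassmannian. The logarithmic Wronskians are those of \cite{bdeng}. Two new steps give the quadratic bound. The first is the Frobenius degeneration in Section \ref{sec:frob}, which allows arbitrary forms in place of the monomials of a Fermat type equation. It recalls Koll\'ar's use of small characteristic in \cite{kollar}. The second is Proposition \ref{height}, which shows that $O(n)$ forms of degree $O(n)$ suffice. Its proof combines a probabilistic estimate of a Morse integral, in the spirit of Demailly \cite{dem11}, with differentiation in the parameters, as in \cite{voisin,siu}.

\section{Jets and punctual subschemes}\label{sec:jets}

We embed $Y\subset\PP^M$ by $|H|$, and write $S_j$ for the forms of degree $j$ on $\PP^M$. The letter $H$ also denotes $\calo_{\PP^M}(1)$ and its pullbacks. We use additive notation for $\QQ$-line bundles. The letter $\Gamma$ always denotes a smooth connected projective curve.

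\subsection{Tautological bundles}
Let $\hilb^\ell_\bullet\subset\PP^M\times\hilb^\ell(\PP^M)$ be the closed set of pairs $(x,\xi)$ such that $\xi$ has length $\ell$ and is supported at $x$. It is projective over $\ZZ$. Let $\cala_j$ be the rank $\ell$ bundle on it with fibre $H^0(\calo_\xi(j))$. Over any field, a subscheme of length $\ell$ imposes independent conditions on forms of degree $j\ge\ell-1$, and it is cut out by forms of any given degree $j\ge\ell$. In particular
\begin{equation}\label{generated}
S_j\otimes\calo\to\cala_j\quad\text{is surjective for }j\ge\ell-1.
\end{equation}

\begin{lemma}\label{numerical}
The line bundles $\det\cala_j$ and $\det\cala_0+j\ell H$ are numerically equivalent.
\end{lemma}

\begin{proof}
A map $\Gamma\to\hilb^\ell_\bullet$ gives a flat family $\Xi\subset\Gamma\times\PP^M$ supported on the graph of $x:\Gamma\to\PP^M$. Filter $\calo_\Xi$ by the powers of the ideal of the graph, saturated as $\calo_\Gamma$-modules. The graded pieces are vector bundles on the graph, of total rank $\ell$. Twisting by $\calo(j)$ therefore adds $j\ell\deg x^*H$ to the degree.
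\end{proof}

\subsection{Compactification of the jets of $X$ and of $Y\setminus X$}\label{subsec:comp}
Fix integers $s\ge\dim Y$ and $d\ge5\cdot10^4s^2$, and put
\[m=35s,\qquad k=70s.\]
Partition $Y$ into finitely many smooth locally closed subvarieties, with a single stratum if $Y$ is smooth. Let $\calh\subset\hilb^{k+1}_\bullet$ be the closure of the set of curvilinear subschemes of length $k+1$ of the strata. A stratum of dimension $N\ge1$ contributes a variety of dimension $N+k(N-1)$, so
\begin{equation}\label{dimh}
\dim\calh\le s+k(s-1)<70s^2.
\end{equation}

Put $V=H^0(Y,dH)$. A point $(x,\xi)\in\calh$ and a line $\Lambda\subset H^0(\calo_\xi(d))$ determine a $k$-dimensional quotient
\[V\longrightarrow H^0(\calo_\xi(d))/\Lambda.\]
This defines a morphism from the bundle of lines in $\cala_d|_\calh$ to $Y\times\grass^k(V)$, where $\grass^k$ denotes the Grassmannian of $k$-dimensional quotients. Let $\calp$ be its image, let $\cale$ be the universal quotient bundle, and set
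\[\call=\det\cale-kdH.\]
Note that $\det\cale+H$ is ample on $\calp$. For $F\in V$ we define the closed subset
\[\calp_F=\{p\in\calp:\ F\text{ maps to zero in }\cale_p\}.\]

The set $\calp_F$ receives two kinds of jets. If a curvilinear $\xi$ lies in $X=\{F=0\}$, we take for $\Lambda$ the kernel of restriction to the subscheme of length $k$. If $\xi$ lies in $Y\setminus X$, we take $\Lambda=\CC\cdot F|_\xi$. Both theorems will follow from the next statement, which is proved in Section \ref{sec:frob}.

\begin{proposition}\label{ample}
The set of $F\in V$ such that $\call-\frac d{32}H$ is not ample on $\calp_F$ is a closed cone of codimension at least $4s^2$.
\end{proposition}

\section{Morse inequalities and moving linear spaces}\label{sec:morse}

The variety $Y$ plays no role in this section. Fix $\delta\ge1$, and let $\calg$ be the scheme over $\ZZ$ of tuples $G=(G_1,\ldots,G_m)$ of forms of degree $\delta$ on $\PP^s$ with no common zero. It is open in an affine space over $\ZZ$. Given a map $z:\Gamma\to\PP^s$, the vector $G(z)$ spans a line subbundle $z^*\calo(-\delta)\subset\calo_\Gamma^m$. We write $\deg z=\deg z^*\calo(1)$.

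\begin{proposition}\label{height}
Over every algebraically closed field $K$ there is a tuple $G\in\calg(K)$ with the following property. For every map $z:\Gamma\to\PP^s$ and every subbundle $U\subset\calo_\Gamma^m$ of rank at most $2s$ which contains $G(z)$,
\[-\deg U\ge\Big(\frac\delta3-2s\Big)\deg z.\]
\end{proposition}

The corresponding statement for the complete linear system is easy.

\begin{example}[The Veronese embedding]\label{example}
Let $M_\delta$ be the kernel of the evaluation map $H^0(\PP^s,\calo(\delta))\otimes\calo\to\calo(\delta)$. Its fibre at $z$ is spanned by the forms $(z_ix_j-z_jx_i)g(x)$ with $\deg g=\delta-1$. Hence $M_\delta(1)$ is globally generated in every characteristic.

Suppose that $G$ lists all the monomials of degree $\delta$, and that $U$ has rank $u$. Then the dual of $U/z^*\calo(-\delta)$ is a quotient of $z^*M_\delta$ of rank $u-1$, and so $-\deg U\ge(\delta-u+1)\deg z$; compare \cite[\S2.1]{ghx}. However, for $\delta\ge s$ the number of monomials is exponential in $s$. Proposition \ref{height} gives a comparable inequality with only $35s$ forms.
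\end{example}

Consider the incidence scheme
\[\calz=\{(G,z,U)\in\calg\times\PP^s\times\grass(2s,m):\ G(z)\in U\},\]
where $\grass(2s,m)$ parametrises subspaces of dimension $2s$. It is a Grassmann bundle over $\calg\times\PP^s$, so it is smooth and projective over $\calg$, with irreducible fibres $\calz_G$. We will use the line bundle
\[L=(\det U^*)^{\otimes3}\otimes\calo_{\PP^s}(-2\delta).\]

\subsection{Existence of sections}
We need the following case of Demailly's theorem.

\begin{theorem}[Holomorphic Morse inequalities \cite{dem85}]\label{morse}
Let $L$ be a Hermitian line bundle with Chern form $\Theta$ on a compact complex manifold $Z$ of dimension $D$. Let $Z(\le1)$ be the set where $\Theta$ is nondegenerate and has at most one negative eigenvalue. Then
\[h^0(Z,L^{\otimes\nu})\ge\frac{\nu^D}{D!}\int_{Z(\le1)}\Theta^D-o(\nu^D).\]
\end{theorem}

\begin{lemma}\label{sections}
There is an integer $\nu>0$ such that $H^0(\calz_G,L^{\otimes\nu})\ne0$ for every point $G$ of $\calg$, in every characteristic.
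\end{lemma}

\begin{proof}
The scheme $\calg$ is irreducible. By semicontinuity it is enough to treat a complex tuple $G$ with algebraically independent coefficients.

The manifold $\calz_G$ is the pullback of $\flag(1,2s;m)\to\PP^{m-1}$ by the finite map $G:\PP^s\to\PP^{m-1}$. Give $\CC^m$ its standard metric. A tangent vector to the flag variety at $y\subset U$ has three components
\[\alpha:y\to U\cap y^\perp,\qquad\beta:y\to U^\perp,\qquad\gamma:U\cap y^\perp\to U^\perp,\]
and $(\alpha,\beta)$ is its image in $T_y\PP^{m-1}$. Up to a common positive factor, the curvature forms of $y^*$ and $\det U^*$ are $|\alpha|^2+|\beta|^2$ and $|\beta|^2+|\gamma|^2$. The curvature of $\frac13L$ is therefore the pullback of
\[|\gamma|^2+\tfrac13\big(|\alpha|^2+|\beta|^2\big)-|\alpha|^2.\]

Let $z$ be a point where $dG$ is injective; this holds almost everywhere. Identify $T_z\PP^s$ with a subspace $\CC^s\subset T_y\PP^{m-1}\simeq\CC^{m-1}$. The curvature is the direct sum of a positive vertical form and the form $\frac13I-\Pi$ on $\CC^s$. Here $\Pi$ is the compression to $\CC^s$ of the orthogonal projection onto $U\cap y^\perp$. As $U$ runs through the fibre over $z$, the space $U\cap y^\perp$ is a uniformly distributed subspace of dimension $2s-1$ in $\CC^{m-1}$. The distribution of the eigenvalues of $\Pi$ does not depend on $z$. Hence the integral in Theorem \ref{morse} is a positive multiple of
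\[J=\EE\Big[\det\big(\tfrac13I-\Pi\big)\cdot\mathbf 1_{\{\text{at most one eigenvalue of $\Pi$ exceeds }1/3\}}\Big].\]
We show that $J>0$.

Let $\lambda$ be the largest eigenvalue of the positive semidefinite matrix $\Pi$. The average of $\langle\Pi v,v\rangle^j$ over unit vectors $v\in\CC^s$ is at least $\lambda^j$ times the average of $|v_1|^{2j}$, and the latter is $\binom{s+j-1}{j}^{-1}$. For fixed $v$, the random variable $\langle\Pi v,v\rangle$ has the beta distribution with parameters $2s-1$ and $m-2s$. Taking $j=3s$, we get
\[\EE\,\lambda^{3s}\le\binom{4s-1}{3s}\prod_{i=0}^{3s-1}\frac{2s-1+i}{m-1+i}.\]
The binomial coefficient equals $\frac14\binom{4s}{s}\le\frac14(256/27)^s$. The numerators in the product have arithmetic mean less than $7s/2$, and each denominator is at least $34s$. So
\begin{equation}\label{moment}
\EE\,\lambda^{3s}\le\frac14\Big(\frac{256}{27}\Big)^s\Big(\frac7{68}\Big)^{3s}\le\frac14\Big(\frac29\Big)^{3s}.
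\end{equation}

By Markov's inequality $\lambda\le2/9$ with probability at least $3/4$, and then the determinant is at least $9^{-s}$. If exactly one eigenvalue exceeds $1/3$, the absolute value of the determinant is at most
\[3^{-(s-1)}\big(\lambda-\tfrac13\big)\le3^{-s}(3\lambda)^{3s}.\]
Using \eqref{moment} once more,
\[J\ge\frac34\,9^{-s}-\frac14\,3^{-s}\Big(\frac8{27}\Big)^s>0.\qedhere\]
\end{proof}

\subsection{Differentiating the sections}
In the rest of this section we work over the field $K$.

\begin{lemma}\label{multiplicity}
A nonzero section of $L^{\otimes\nu}$ on $\calz_G$ has multiplicity at most $\nu(\delta+6s)$ at every point.
\end{lemma}

\begin{proof}
Given $(z_0,U_0)\in\calz_G$, choose a hyperplane $W\subset K^m$ not containing $G(z_0)$. The rational map
\[\PP^s\times\grass(2s-1,W)\dashrightarrow\calz_G,\qquad(z,U')\mapsto\big(z,\,K\cdot G(z)+U'\big)\]
is an isomorphism over $\{z:G(z)\notin W\}$. It is defined outside the set $\{G(z)\in U'\}$, which has codimension at least two. It pulls back $\det U^*$ to $\calo(\delta)\boxtimes\calo(1)$.

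Our section therefore becomes a section of $\calo(\nu\delta)\boxtimes\calo(3\nu)$. In a standard affine chart of the Grassmannian the Pl\"ucker coordinates have degree at most $2s-1$. Near the given point the section is thus a nonzero polynomial of total degree at most $\nu\delta+3\nu(2s-1)$.
\end{proof}

\begin{lemma}\label{fields}
The bundle $T_\calz\otimes\calo_{\PP^s}(1)$ is globally generated.
\end{lemma}

\begin{proof}
The map $\calz\to\PP^s\times\flag(1,2s;m)$ which sends $(G,z,U)$ to $(z,\,K\cdot G(z)\subset U)$ is equivariant for $\GL_{s+1}\times\GL_m$. The vector fields coming from this action span every tangent space of the target. The kernel of the differential consists of the tuples $G'$ with $G'(z)\in K\cdot G(z)$. This is the bundle $M_\delta^{\oplus m}\oplus\calo\cdot G$, and $M_\delta(1)$ is globally generated by Example \ref{example}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{height}]
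Apply Lemma \ref{sections} at the generic point of $\calg_K$. We obtain a nonempty open subset $\calg^0\subset\calg_K$ and a section $P$ of $L^{\otimes\nu}$ on $\calz|_{\calg^0}$ which is nonzero on every fibre. We claim that any $G\in\calg^0(K)$ has the required property.

Let $z$ and $U$ be given. Adding general constant vectors to $U$ and saturating does not decrease $\deg U$, so we may assume that $U$ has rank $2s$. We then have a map $\Gamma\to\calz_G\subset\calz$. Let $\mu$ be the smallest multiplicity of $P$, on the total space $\calz$, at a point of the image. Multiplicities do not decrease under restriction to $\calz_G$, so $\mu\le\nu(\delta+6s)$ by Lemma \ref{multiplicity}.

The terms of order $\mu$ in the Taylor expansion of $P$ form a nonzero section of the pullback of $\sym^\mu\Omega_\calz\otimes L^{\otimes\nu}$ to $\Gamma$. By Lemma \ref{fields}, $\Omega_\calz$ is a subbundle of a direct sum of copies of $\calo_{\PP^s}(1)$. This inclusion is locally split. Hence, in any characteristic, $\sym^\mu\Omega_\calz$ is a subbundle of a direct sum of copies of $\calo_{\PP^s}(\mu)$. It follows that $L^{\otimes\nu}\otimes\calo_{\PP^s}(\mu)$ has a nonzero section on $\Gamma$, and so
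\[0\le-3\nu\deg U-2\nu\delta\deg z+\nu(\delta+6s)\deg z.\]
Dividing by $3\nu$ gives the result.
\end{proof}

\section{Frobenius degeneration on the curvilinear Hilbert scheme}\label{sec:frob}

We return to the notation of \S\ref{subsec:comp}. We will use the following theorem twice. It requires no flatness.

\begin{theorem}[Openness of ampleness {\cite[4.7.1]{ega}}]\label{open}
Let $Z\to T$ be a proper morphism of noetherian schemes and let $L$ be a line bundle on $Z$. The set of points $t\in T$ such that $L$ is ample on $Z_t$ is open.
\end{theorem}

\subsection{The special equations}
Define $\calp'\subset\PP^M\times\grass^k(S_d)$ and $\calp'_F$ in the same way as $\calp$ and $\calp_F$, with $S_d$ in place of $V$. By \eqref{generated}, composition with $S_d\to V$ gives a morphism $\calp\to\calp'$ which preserves $\cale$ and $H$. It is finite, because $\det\cale+H$ is ample on both sides. For $F\in S_d$ it maps $\calp_F$ into $\calp'_F$.

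Fix an isomorphism of fields $\CC\simeq\overline\QQ_2$. Any finite amount of algebraic data is then defined over a finite extension of $\QQ_2$. We denote the ring of integers of this extension by $R$ and enlarge it when needed. It is a discrete valuation ring, with residue field contained in $K=\overline\FF_2$.

Take the closures of $Y$ in $\PP^M_R$ and of $\calh$ in $(\hilb^{k+1}_\bullet)_R$. Let $Y_0$ and $\calh_0$ be their special fibres over $K$. They may be reducible or nonreduced. We only need that
\[\dim Y_0\le s,\qquad\dim\calh_0<70s^2,\]
which follows from flatness and \eqref{dimh}, and that $x\in Y_0$ for all $(x,\xi)\in\calh_0$. Applying the construction of $\calp'$ to the closure of $\calh$ gives a projective model of $\calp'$ over $R$.

Let $q$ be the power of $2$ with $k<q\le2k$, and write
\[d=q\delta+e,\qquad k\le e<k+q\le3k.\]
Over $K$, choose linear forms $\tau_0,\ldots,\tau_s$ with no common zero on $Y_0$. Also choose forms $G_1,\ldots,G_m$ of degree $\delta$ as in Proposition \ref{height}.

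\begin{lemma}\label{corank}
There are forms $a_1^t,\ldots,a_m^t$ of degree $e$ on $\PP^M_K$, depending linearly on $t\in K^{4s^2}$, with the following property. For every $t\ne0$ and every $(x,\xi)\in\calh_0$, the kernel of
\[K^m\to H^0(\calo_\xi(e)),\qquad(c_i)\mapsto\sum_ic_ia_i^t|_\xi\]
has dimension at most $2s-1$.
\end{lemma}

\begin{proof}
Write $a_i^t=\sum_jt_ja_{ij}$, and fix $t\ne0$ and $\xi$. The map above is a $(k+1)\times m$ matrix depending linearly on the forms $a_{ij}$. Since $e\ge k$, every matrix occurs, by \eqref{generated}. The matrices with kernel of dimension at least $2s$ have codimension
\[2s(k+1-m+2s)=74s^2+2s.\]
This exceeds the dimension of $\calh_0\times\PP^{4s^2-1}$. So a generic choice of the $a_{ij}$ works for all $\xi$ and $t$ at once.
\end{proof}

Our special equations are the forms of degree $d$
\begin{equation}\label{special}
F_t=\sum_{i=1}^ma_i^t\cdot G_i(\tau_0^q,\ldots,\tau_s^q).
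\end{equation}

\subsection{Positivity in characteristic $2$}

\begin{lemma}\label{specialample}
For every nonzero $t\in K^{4s^2}$, the class $\call-\frac d{32}H$ is ample on the subset $\calp'_{F_t}$ of the special fibre of $\calp'$.
\end{lemma}

\begin{proof}
The class $\call+(kd+1)H=\det\cale+H$ is ample. It is therefore enough to show that $\call-\frac d{31}H$ is nef, since the class in the statement lies strictly between these two.

Consider a map $\Gamma\to\calp'_{F_t}$. After a finite cover, it comes from a map $(x,\Xi):\Gamma\to\calh_0$ and a line subbundle $\Lambda\subset\cala_d$. Thus $\cale=\cala_d/\Lambda$ on $\Gamma$, and $F_t$ maps to zero in $\cale$. Let $p:\Xi\to\Gamma$ be the projection and put $h=\deg x^*H$. The map
\[\Phi=(\tau_0^q:\cdots:\tau_s^q)\]
is regular near $Y_0$. Put $z=\Phi\circ x:\Gamma\to\PP^s$, so that $\deg z=qh$.

We claim that $\Phi|_\Xi=z\circ p$. Suppose for instance that $\tau_0\circ x$ is not identically zero. On the generic fibre of $p$, the function $\tau_i/\tau_0$ is the sum of an element of $K(\Gamma)$ and a nilpotent element $\eta$ with $\eta^{k+1}=0$. Since $q$ is a power of the characteristic and $q>k$, the function $(\tau_i/\tau_0)^q$ belongs to $K(\Gamma)$. So the two maps agree on the generic fibre. As $p$ is flat, they agree on $\Xi$.

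It follows that $\calo_\Xi(q\delta)\simeq p^*z^*\calo(\delta)$, and that this isomorphism takes $G_i(\tau_0^q,\ldots,\tau_s^q)$ to $p^*G_i(z)$. By the projection formula, $\cala_d\simeq\cala_e\otimes z^*\calo(\delta)$. Hence
\[\calb=\cale\otimes z^*\calo(-\delta)\]
is the quotient of $\cala_e$ by a line subbundle. It is globally generated by \eqref{generated}, and
\begin{equation}\label{degb}
\deg\calb=\deg\cale-kq\delta h=\deg\call+keh.
\end{equation}

Let $U$ be the kernel of the composition $\calo_\Gamma^m\to\cala_e\to\calb$, where the first map is given by the forms $a_i^t$. It is a subbundle of $\calo_\Gamma^m$, and it has rank at most $2s$ by Lemma \ref{corank}. By \eqref{special}, the vanishing of $F_t$ in $\cale$ says precisely that $U$ contains $G(z)$.

The sheaf $\calo_\Gamma^m/U$ embeds in $\calb$. The cokernel is globally generated, so it has nonnegative degree, and $-\deg U\le\deg\calb$. Combining this with Proposition \ref{height} and \eqref{degb}, we get
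\[\deg\call\ge\Big(\frac{q\delta}3-2sq-ke\Big)h.\]
Finally, $q\le2k$, $e<3k$, $k=70s$ and $s^2\le d/(5\cdot10^4)$ give
\[\frac{q\delta}3-2sq-ke\ge\frac d3-k-4sk-3k^2\ge\frac d3-15050s^2\ge\Big(\frac13-\frac{301}{1000}\Big)d>\frac d{31}.\qedhere\]
\end{proof}

\subsection{Proof of Theorem \ref{maintechnical}: returning to characteristic zero}

\begin{proof}[Proof of Proposition \ref{ample}]
Lift the coefficients of $\tau_i$, $G_i$ and $a_{ij}$ to $R$. Then \eqref{special} defines a linear map $t\mapsto F_t$ from $\CC^{4s^2}$ to $S_d$, and hence to $V$.

Let $t\ne0$. Rescaling $t$ does not change $\calp'_{F_t}$. After enlarging $R$ we may thus assume that $t\in R^{4s^2}$ and that its reduction is nonzero. The vanishing of $F_t$ in $\cale$ defines a projective $R$-scheme, and $\call-\frac d{32}H$ is ample on its special fibre by Lemma \ref{specialample}. By Theorem \ref{open} this class is ample on the generic fibre $\calp'_{F_t}$. By finiteness it is ample on $\calp_{F_t}$.

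Let $\hat B\subset V$ be the set in the statement. It is invariant under $\CC^*$. It is closed by Theorem \ref{open}, applied to the projection $\{(F,p):p\in\calp_F\}\to V$. If $\hat B$ is empty there is nothing to prove. Otherwise $0\in\hat B$, while $F_t\notin\hat B$ for $t\ne0$. So the $F_t$ form a subspace of $V$ of dimension $4s^2$ which meets $\hat B$ only at the origin. Therefore $\hat B$ has codimension at least $4s^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maintechnical}]
Take $s=n+1$, and let $X=\{F=0\}$ be smooth with $F\notin\hat B$. A curvilinear subscheme of length $k$ in $X$ extends to one of length $k+1$. Hence, by passing to the closure, the quotients $V\to H^0(\calo_\xi(d))$ define a morphism $\chilb^k(X)\to\calp_F$. It is injective because $d\ge k$, so it is finite. By Lemma \ref{numerical}, the pullback of $\call$ is numerically equivalent to $\det\calo_X^{[k]}$. Since $H$ is nef, $\call$ is ample on $\calp_F$, and the theorem follows.
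\end{proof}

\section{Proof of Theorem \ref{mainthm}}\label{sec:proof}

For an entire curve $f:\CC\to Y$, we write $S_f(r)$ for any quantity which is $O(\log^+T_f(r,H)+\log r)$ outside a set of finite measure. We recall three classical results, see \cite{kob,nw}.
\begin{enumerate}[(a)]
\item (Nevanlinna) If $\varphi$ is a nonzero meromorphic function on $\CC$ with $T(r,\varphi)=O(T_f(r,H))$, then for each $j$ the mean of $\log^+|\varphi^{(j)}/\varphi|$ on the circle of radius $r$ is $S_f(r)$.
\item (Brody) A compact complex space with no nonconstant entire curve is Kobayashi hyperbolic.
\item (Green) Let $X$ be an effective Cartier divisor in a compact complex space $Y$. If neither $X$ nor $Y\setminus X$ contains a nonconstant entire curve, then $Y\setminus X$ is hyperbolic and hyperbolically embedded in $Y$.
\end{enumerate}

The next lemma is the usual Wronskian estimate. It takes the place of the vanishing theorem for jet differentials.

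\begin{lemma}\label{lift}
Let $X=\{F=0\}\in|dH|$, and let $f:\CC\to Y$ be a nonconstant entire curve. Then $f$ has a holomorphic lift $\hat f:\CC\to\calp_F$ such that
\[T_{\hat f}(r,\call)\le\begin{cases}S_f(r)&\text{if }f(\CC)\subset X,\\ N_f^{(k)}(r,X)+S_f(r)&\text{otherwise.}\end{cases}\]
\end{lemma}

\begin{proof}
Write $f=(f_0:\cdots:f_M)$ with entire functions having no common zero. This trivialises $f^*H$. Every $g\in V$ then gives an entire function $g(f)$, with $|g(f)|=O(\|f\|^d)$.

Outside a discrete subset of $\CC$, the map $f$ is an immersion into a single stratum of $Y$. At such points its $k$-jet defines a curvilinear subscheme $\xi$ belonging to $\calh$. If $f(\CC)\subset X$, let $\Lambda$ be the kernel of restriction to the subscheme of length $k$. Otherwise discard the zeros of $F(f)$ as well, and let $\Lambda=\CC\cdot F|_\xi$. In both cases we obtain a point of $\calp_F$.

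Let $W$ denote the Wronskian, and let $g_1,\ldots,g_k$ run through a basis of $V$. The Pl\"ucker coordinates of this point are, in the two cases,
\[w=W(g_1(f),\ldots,g_k(f))\qquad\text{and}\qquad w=\frac{W(F(f),g_1(f),\ldots,g_k(f))}{F(f)}.\]
These functions are meromorphic, so the lift extends holomorphically to $\CC$. In the first case they have no poles. In the second they are combinations of the functions $F(f)^{(j)}/F(f)$, $j\le k$, with entire coefficients. Their pole order at any point is therefore at most $\min(k,\operatorname{ord}F(f))$.

Suppose that $w$ is not identically zero. The quotient $w/(g_1(f)\cdots g_k(f))$ does not change when all the entries of the Wronskian are divided by $g_1(f)$. So it is a polynomial in expressions $\varphi^{(j)}/\varphi$, where $\varphi$ is one of $g_i(f)/g_1(f)$ or, in the second case, $F(f)/g_1(f)$. By (a),
\[\int_0^{2\pi}\log\max_w|w(re^{i\theta})|\,\frac{d\theta}{2\pi}\le kd\,T_f(r,H)+S_f(r).\]
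By Jensen's formula, $T_{\hat f}(r,\det\cale)$ is at most this integral plus the counting function of the poles, up to a constant. Subtracting $kd\,T_f(r,H)$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Take $s=\lfloor\sqrt{d/(5\cdot10^4)}\rfloor$. Then
\[s\ge n+1,\qquad4s^2\ge\frac d{5\cdot10^4},\qquad k=70s\le\sqrt d.\]
Let $B\subset|dH|$ be the projectivisation of the cone in Proposition \ref{ample}. It has the required codimension.

Let $X=\{F=0\}$ lie outside $B$, and let $f:\CC\to Y$ be nonconstant. Since $\call-\frac d{32}H$ is ample on $\calp_F$,
\begin{equation}\label{final}
\frac d{32}\,T_f(r,H)\le T_{\hat f}(r,\call)+O(1).
\end{equation}
Suppose that $f(\CC)$ lies in $X$ or in $Y\setminus X$. Replacing $f$ by $f\circ\exp$, we may assume that $f$ is transcendental, so that $T_f(r,H)/\log r\to\infty$. But Lemma \ref{lift} and \eqref{final} give $T_f(r,H)\le S_f(r)$, a contradiction.

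Statements (1) and (2) now follow from (b) and (c). By (1), a nonconstant entire curve in $Y$ is not contained in $X$. So (3) follows from Lemma \ref{lift} and \eqref{final}.
\end{proof}

\begin{remark}\label{limit}
The degree of the equations \eqref{special} is at least $q\delta$, and the argument needs both factors to grow linearly with $n$. The forms $G_i$ must have no common zero, so $m\ge n+2$, and we use $q>k\ge m$. The dimension count of Lemma \ref{corank} only excludes kernels of dimension larger than about $n$. On the other hand, $G$ maps a line of $\PP^s$ into a constant subspace of dimension at most $\delta+1$, so $\delta$ must be at least about $n$ as well. A linear bound for arbitrary $Y$ would therefore require a different degeneration.
\end{remark}

\end{document}
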